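\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[lemma]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}

\title{\sffamily\bfseries Sums of rational cubes along shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the curves $x^3+y^3=p+h$ as $p$ runs over the primes. Their $3^\infty$-Selmer corank is shown to be $1$ for $100\%$ of those with root number $-1$, and $0$ for a positive proportion of the others. In particular, a positive proportion of the numbers $p+h$ are not sums of two rational cubes. Granting the recently announced $3$-converse theorem, every large integer is a prime plus two positive rational cubes.

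The main tool is a Bombieri--Vinogradov theorem for products of arbitrary bounded functions, each omitting one of $m$ variables. Its exponent of distribution decays polynomially in $m$, whereas the tail bounds for Selmer coranks decay exponentially.
\end{abstract}

\section{Introduction}
For a nonzero integer $n$, let $E_n/\Q$ be the elliptic curve $x^3+y^3=nz^3$. Write $w(n)$ for its root number and $s(n)$ for the corank of its $3^\infty$-Selmer group. The rank of $E_n$ is at most $s(n)$, and \cite{DD} gives
\begin{equation}\label{eq:parity}
(-1)^{s(n)}=w(n).
\end{equation}
Unless $n$ is a cube or twice a cube, it is a sum of two rational cubes exactly when $E_n$ has positive rank.

Alp\"oge, Bhargava and Shnidman \cite{ABS} proved that at least $2/21$ of all integers are such sums and that at least $1/6$ are not. Koymans and Smith \cite{KS} found the distribution of the $3$-Selmer groups of the $E_n$, raising the second figure to $31.95\%$. Their work builds on Smith's method for higher Selmer groups \cite{Smi}. At the other extreme, Sylvester's conjecture on prime values of $n$ has been settled by Yin and by Burungale and Tian; see \cite{BTSyl}.

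The shifted primes $p+h$ fall between these two regimes. They typically have too many prime factors for a direct descent. They also have density about $1/\log H$ up to height $H$, which is far below the error terms in the statistical results.

\subsection{Results}
\begin{theorem}\label{thm:main}
There is an absolute $c>0$ such that the following hold as $H\to\infty$, uniformly for integers $h$ with $0<|h|\le H$.
\begin{enumerate}
\item[\rm(1)] We have $s(p+h)\le2$ for all but $o(\pi(H))$ primes $p\le H$. Hence $s(p+h)=1$ for $100\%$ of the primes with $w(p+h)=-1$.
\item[\rm(2)] We have $s(p+h)=1$ for at least $(5/12-o(1))\pi(H)$ primes $p\le H$.
\item[\rm(3)] We have $s(p+h)=0$ for at least $c\,\pi(H)$ primes $p\le H$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For each $h\ne0$, a positive proportion of the numbers $p+h$ are not sums of two rational cubes.
\end{corollary}

To produce points we need the implication
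\begin{equation}\label{eq:converse}
s(n)=1\ \Longrightarrow\ \operatorname{rank}E_n(\Q)=1.
\end{equation}
It is a case of the converse theorem announced in \cite{OA}; see \cite{BTnotes} for an exposition and \cite{Kriz} for an earlier approach. We use it only where we say so. A curve $E_n$ of positive rank has dense rational points in its real locus, so the case $H=N$, $h=-N$ of Theorem \ref{thm:main} gives the following.

\begin{corollary}
Assume \eqref{eq:converse}. Then every large integer $N$ equals $p+x^3+y^3$ with $p$ prime and $x,y$ positive rationals, for at least $(5/12-o(1))\pi(N)$ primes $p$.
\end{corollary}

Theorem \ref{thm:main} is deduced from a result on general sifted sets.

\begin{mydef}
Fix an integer $g\ge1$. For each prime $p\le H^{1/2}$, choose a set $\Omega_p$ of at most $\min(g,p-1)$ classes modulo $p$, with $0\notin\Omega_p$ if $p>\log H$. The associated \emph{sifted set} is
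\[
\mathscr S=\{n:\ 0<|n|\le H,\ n\notin\Omega_p\text{ for all }p\le H^{1/2}\}.
\]
We put $V(z)=\prod_{p\le z}(1-|\Omega_p|/p)$.
\end{mydef}

\begin{theorem}\label{thm:sieve}
Fix integers $g,j,t\ge1$ and reals $0<\beta<\beta'\le1$, and put $m=2t+4$. If $H$ is large in terms of these, the number of $n\in\mathscr S$ that have $s(n)>j$ and at least $m$ distinct prime factors in $(H^\beta,H^{\beta'}]$ is at most
\[
C_g\,3^{-jt}\,H\,V(H^{\beta/m}),
\]
where $C_g$ depends only on $g$. If $m\beta'\le1/2$, the bound may be multiplied by $(\log(\beta'/\beta))^m/m!$.
\end{theorem}

\begin{corollary}\label{cor:dim}
Fix $g$, $j$, $C$ and $0\le\kappa<\frac j2\log3$. Suppose that $V(H^\beta)\le C\beta^{-\kappa}V(H^{1/2})$ for $0<\beta\le1/2$. Then the number of $n\in\mathscr S$ with $s(n)>j$ is $o(HV(H^{1/2}))$.
\end{corollary}

Since $\frac12\log3=0.549\ldots$, we may take $j=1$ in sieve dimension at most $1/2$. For instance, $s(a^2+b^2+h)\le1$ for $100\%$ of the integers $a^2+b^2$ with $a,b$ coprime, whenever $h\ne0$. The corollary also includes the case where every $\Omega_p$ is empty, which needs neither the sieve nor Section \ref{sec:cyl}.

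We expect $s(p+h)=0$ for $100\%$ of the primes with $w(p+h)=+1$, and we fall short of proving this. For $j=1$, each further pair of large prime factors gains a factor $3$ in Theorem \ref{thm:sieve}. For a typical $n$, it costs a factor $e^2$ in the sieve.

\subsection{A Bombieri--Vinogradov theorem for cylinder functions}
A \emph{cylinder function} of $x_1,\dots,x_m$ is a product $g_1\cdots g_m$, where $|g_i|\le1$ and $g_i$ does not depend on $x_i$. The conditions that define higher Selmer groups are combinations of cylinder functions of the prime factors of $n$. To sieve, we need their distribution in progressions.

\begin{theorem}\label{thm:BV}
Let $m\ge2$. Let $\mathcal R$ be a set of $N$ pairwise coprime positive integers $r\le D$ with $\varphi(r)/r\ge1-1/N$, and let $a_r$ be coprime to $r$. Let $I_1,\dots,I_m$ be finite arithmetic progressions with at least $D^{3m}$ terms, whose differences are coprime to every $r$. Then any cylinder function $f$ on $I=\prod I_i$ satisfies
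\[
\frac1N\sum_{r\in\mathcal R}\Big|\E_{x\in I}\,f(x)\big(r\one_{x_1\cdots x_m\equiv a_r\,(r)}-1\big)\Big|\ll_m N^{-c_m}
\]
for some $c_m>0$ depending only on $m$.
\end{theorem}

For $m=2$, this is a weak form of the classical theorem for convolutions \cite[Chapter 17]{IK}. In general, the obvious use of Cauchy--Schwarz creates $2^m$ different moduli, and so requires progressions of length $D^{2^{m-1}}$. That would be too weak for any part of Theorem \ref{thm:main} by our argument. The proof below never uses more than $m$ moduli at once. It resembles the concatenation theorems of Tao and Ziegler \cite{TZ}, and it borrows the device of replacing a function by a dual function, as in Peluse and Prendiville \cite{PP}.

On the arithmetic side, the use of grids of twists, and of alternating sums over cubes to control each Selmer level, is due to Smith \cite{Smi}. The treatment of these sums by Cauchy--Schwarz follows \cite{KS}; see also \cite{KPS}. We carry this out with Koch's presentation of a pro-$3$ Galois group \cite{Koch} and the arithmetic Milnor invariants of Morishita \cite{Mor}.

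Section \ref{sec:cyl} proves Theorem \ref{thm:BV}. Section \ref{sec:symb} defines multilinear symbols and shows that they oscillate, and Section \ref{sec:twist} relates them to $s(n)$. Section \ref{sec:sieve} inserts sieve weights, and Section \ref{sec:final} completes the proofs.

\section{Cylinder functions in arithmetic progressions}\label{sec:cyl}
\subsection{Box norms}
Let $A_1,\dots,A_k$ be finite probability spaces, and let $\mathcal P=(\mathcal P_i)$ consist of a partition of each. A \emph{$\mathcal P$-cylinder function} is a product $g_1\cdots g_k$, where $|g_i|\le1$ and $g_i$ depends on $x_i$ only through its part in $\mathcal P_i$. With $\mathcal C$ denoting complex conjugation, put
\[
\Delta f(x^0,x^1)=\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}f(x_1^{\omega_1},\dots,x_k^{\omega_k}),\qquad B_{\mathcal P}(f)=\E\,\Delta f\ge0.
\]
In this average, $x^0$ is random and each $x_i^1$ is a random point in the part containing $x_i^0$. We write $B(f)$ when all partitions are trivial.

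\begin{lemma}\label{lem:box}
\begin{enumerate}
\item[\rm(1)] Every $\mathcal P$-cylinder function $g$ satisfies $|\E fg|^{2^k}\le B_{\mathcal P}(f)$.
\item[\rm(2)] If $|f|\le1$, some $\mathcal P$-cylinder function $g$ satisfies $|\E fg|\ge B_{\mathcal P}(f)$. It is a product of copies of $f$ and $\bar f$, each with some coordinates replaced by fixed representatives of their parts.
\end{enumerate}
\end{lemma}
\begin{proof}
For trivial partitions, (1) is the standard consequence of $k$ applications of Cauchy--Schwarz \cite{BNS}. In general, apply this on each product of parts and use convexity. For (2), choose a random representative of every part, and let $x_i^1$ be the representative of the part of $x_i^0$. Some choice of representatives gives at least the average.
\end{proof}

\subsection{Restriction to residue classes}
In the next two proofs, a quantity is \emph{large} if it is at least $c\delta^C$, where $c,C>0$ depend only on the number of variables.

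\begin{lemma}\label{lem:inherit}
Suppose each $A_i$ carries partitions $\pi_r$ indexed by a set of $N$ elements $r$, and that any $k+1$ or fewer of them are independent. Write $B_r$ for the box average using $\pi_r$ in every coordinate. If $|U|\le1$, then
\[
\E_rB_r(U)\ll_k\big(B(U)+1/N\big)^{c_k}.
\]
\end{lemma}
\begin{proof}
For $k=1$, Bessel's inequality gives $\sum_r(B_r(U)-B(U))\le1$. We induct on $k$. Put $\delta=\E_rB_r(U)$. We may assume that $N$ exceeds a suitable power of $2/\delta$, and must show that $B(U)$ is large.

For $J\subseteq\{1,\dots,k\}$, say that a function has \emph{type $(r,J)$} if it is bounded by $1$ and depends on each $x_i$ with $i\notin J$ only through $\pi_r$. Let $\mathcal D$ be a downward closed family of proper subsets, and consider the statement that
\begin{equation}\label{eq:stat}
\E_r\Big|\E\,U\,g_r\prod_{J\in\mathcal D}f_{r,J}\Big|\ \text{ is large}
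\end{equation}
for some cylinder functions $g_r$ and some $f_{r,J}$ of type $(r,J)$. By Lemma \ref{lem:box}(2), this holds for the family of all proper subsets. For the empty family it implies that $B(U)$ is large. So it is enough to remove a maximal element $J$ from $\mathcal D$.

Put $P_r=Ug_r\prod_{J'\ne J}f_{r,J'}$. Let $\bar f_r$ be the conditional expectation of $P_r$ given the $x_i$ with $i\in J$ and the $\pi_r$-parts of the other coordinates. By Cauchy--Schwarz, \eqref{eq:stat} remains true if we replace $f_{r,J}$ by $f_r$. Do so, and put $S_r=\prod_{J'\in\mathcal D}f_{r,J'}$. Then
\[
\E_rB(US_r)=\E\big[\Delta U\cdot\E_r\Delta S_r\big]
\]
is large. Hence so is $\E|\E_r\Delta S_r|^2=\E_{r,r'}B(S_r\bar S_{r'})$.

Write $B^J_r$ for the box average using $\pi_r$ in the coordinates of $J$ and the trivial partition elsewhere. Define $B^J_{r,r'}$ likewise from the common refinement of $\pi_r$ and $\pi_{r'}$. Every $J'\ne J$ in $\mathcal D$ omits an element of $J$. So Lemma \ref{lem:box}(2) followed by Lemma \ref{lem:box}(1) shows that $\E_{r,r'}B^J_{r,r'}(f_r\bar f_{r'})$ is large. The terms $r=r'$ contribute at most $1/N$.

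For $r\ne r'$, condition on the $x_i^0,x_i^1$ with $i\in J$. Then $\Delta f_r$ and $\Delta f_{r'}$ are independent. Their conditional means are box averages in the remaining coordinates, so they lie in $[0,1]$. Thus $\E_r\E_{r'\ne r}B^J_{r,r'}(f_r)$ is large.

Now fix $r$, the $x_i^0,x_i^1$ with $i\notin J$, and a part of $\pi_r$ in each coordinate of $J$. On these parts, any $k$ of the $\pi_{r'}$ with $r'\ne r$ are independent, and $k\ge|J|+1$. Apply the induction hypothesis to the function of the coordinates in $J$ obtained by applying $\Delta$ to $f_r$ in the others. Averaging shows that $\E_rB^J_r(f_r)$ is large. If $J$ is empty, this step is not needed.

By Lemma \ref{lem:box}(2), the $\bar f_r$ have large average correlation with functions of type $(r,J)$, each a product of a cylinder function and functions of types $(r,J\setminus\{i\})$ for $i\in J$. The $P_r$ have the same correlations. This is \eqref{eq:stat} for $\mathcal D\setminus\{J\}$.
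\end{proof}

\subsection{The proof of Theorem \ref{thm:BV}}
We first make the residues exactly independent, as in \cite{AGM}. Let $Z=\prod_r\Z/r\Z$. There are at most $(ND)^m\le D^{2m}$ nontrivial characters $\xi$ of $Z$ involving at most $m$ factors. The mean $c_\xi$ of such a character on $I_i$ has magnitude at most $D^m/|I_i|$. So $\epsilon=\sum|c_\xi|$ is at most $1$.

Let $A_i$ be the disjoint union of $I_i$ and $Z$. Give $I_i$ its uniform probability measure, give $Z$ the measure with density $\epsilon-\sum c_\xi\bar\xi\ge0$, and normalize. On $A_i$, any $m$ of the residues modulo $r$ are uniform and independent. Extending $f$ by zero changes the sum to be bounded by a factor of at most $2^m$, so we work on $\prod A_i$.

Put $\nu_r=r\one_{x_1\cdots x_m\equiv a_r}$. Its mean in any single coordinate is at most $1$. Put $\Phi(f)=\E_r|\E f(\nu_r-1)|$ and $\delta=\Phi(f)$. We may assume that $N$ exceeds a suitable power of $4/\delta$.

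Suppose $\Phi(\prod_{J\in\mathcal D}f_J)$ is large. Here $\mathcal D$ is a downward closed family of proper subsets, and $f_J$ is a function of $x_J=(x_i)_{i\in J}$ bounded by $1$. This holds initially for the family of all proper subsets. Take a nonempty maximal $J$, and put $P=\prod_{J'\ne J}f_{J'}$. For suitable $\epsilon_r$ of magnitude $1$, we have $\Phi(f_JP)=\E f_JF$, where
\[
F(x_J)=\E_r\,\epsilon_r\,\E\big[P(\nu_r-1)\mid x_J\big],\qquad |F|\le2.
\]
So $\E|F|^2$ is large. With the coordinates outside $J$ fixed, $P$ is a cylinder function of $x_J$. Apply Lemma \ref{lem:box}(1) on each product of residue classes modulo $r$, then average $\nu_r$ in a coordinate outside $J$. This gives
\[
\E|F|^2\le\E_r|\E\bar FP\nu_r|+|\E\bar FP|\le\E_rB_r(F)^{2^{-|J|}}+B(F)^{2^{-|J|}}.
\]
By Lemma \ref{lem:inherit}, $B(F)$ is large. Hence $|\E Fg|$ is large for some cylinder function $g$ of $x_J$, and so is $\Phi(gP)$. This removes $J$ from $\mathcal D$.

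We eventually find that $\Phi(1)$ is large. But $\E\nu_r=(\varphi(r)/r)^{m-1}$, so $\Phi(1)\le m/N$. The theorem follows. \qed

\section{Higher R\'edei symbols}\label{sec:symb}
From now on, the parameters of Theorem \ref{thm:sieve} are fixed and $H$ is large. Implied constants may depend on these parameters, except that $\ll_g$ indicates dependence on $g$ alone. Put $L=\log\log H$. A quantity is \emph{very small} if it is $O(\exp(-(\log H)^c))$ for some fixed $c>0$. For $a\in\F_3$, put $\e(a)=\exp(2\pi ia/3)$.

\subsection{Construction of the symbol}
Let $K=\Q(\zeta)$ with $\zeta$ a primitive cube root of unity, and put $\lambda=\zeta-1$. Each prime $\p\nmid3$ of $K$ has a generator $\varpi_\p\equiv1\bmod3$. We fix an ordering of the two primes above each split rational prime.

Let $G$ be the Galois group of the maximal pro-$3$ extension of $K$ that is ramified only above primes $p\le2H$. Define Kummer characters $\chi_\alpha$ by $\sigma(\alpha^{1/3})=\zeta^{\chi_\alpha(\sigma)}\alpha^{1/3}$. Then $\chi_\zeta$, $\chi_3$ and the $\chi_{\varpi_\p}$ form a basis of $H^1(G,\F_3)$. Choose a dual system of generators
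\[
g_1,\quad g_2,\quad (\tau_\p)_\p,
\]
where $\tau_\p$ generates the inertia group of a place above $\p$. Let $\mathcal F$ be the free pro-$3$ group on these generators, and let $\mathcal K$ be the kernel of $\mathcal F\to G$.

Choose $s_\p\in\mathcal F$ lifting a Frobenius element at the same place, so that
\[
\varrho_\p=s_\p\tau_\p s_\p^{-1}\tau_\p^{-N\p}\in\mathcal K.
\]
The maximal pro-$3$ Galois group of $K_\lambda$ has a minimal system of four generators. Choose $w_1,\dots,w_4\in\mathcal F$ lifting their images in $G$.

\begin{lemma}\label{lem:rec}
The $\varrho_\p$ generate $\mathcal K$ as a closed normal subgroup. Let $\theta$ be a continuous homomorphism from $\mathcal F$ to a finite $3$-group. If all $\theta(\varrho_\p)$ and $\theta(w_a)$ lie in a central subgroup $Z$ of exponent $3$, then $\prod_\p\theta(\varrho_\p)=1$.
\end{lemma}
\begin{proof}
This is Koch's argument \cite[Chapter 11]{Koch}. Transgression identifies $\operatorname{Hom}(\mathcal K,\F_3)^{\mathcal F}$ with $H^2(G,\F_3)$. The latter embeds in the Brauer group of $K$, since $K$ has class number one. The value of a class on $\varrho_\p$ is its invariant at $\p$, up to a sign independent of $\p$. Indeed, the local pro-$3$ group has just this one relation. It thus suffices to compare the two on $\chi_u\cup\chi_{\varpi_\p}$ for a local unit $u$, where both are given by $\chi_u(\mathrm{Frob}_\p)$.

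The invariants of a class sum to zero. So a class killing every $\varrho_\p$ is zero, which is the first claim. For the second, apply any character of $Z$ to $\theta|_{\mathcal K}$. The resulting class is inflated from $\theta(\mathcal F)Z/Z$, where the decomposition group at $\lambda$ has trivial image. Its invariant at $\lambda$ is therefore zero.
\end{proof}

For a word $I=(i_1,\dots,i_l)$ in the generators and $w\in\mathcal F$, let $\mu_I(w)\in\Z_3$ be the Magnus coefficient. A homomorphism sending each generator $i$ to $1+N_i$, with the $N_i$ in a topologically nilpotent ideal, sends $w$ to
\begin{equation}\label{eq:magnus}
1+\sum_{l\ge1}\sum_{|I|=l}\mu_I(w)N_{i_1}\cdots N_{i_l}.
\end{equation}
We abbreviate the letter $\tau_\p$ to $\p$.

\begin{mydef}
For distinct rational primes $x_1,\dots,x_k\le2H$ other than $3$, put
\[
[x_1,\dots,x_k]=\sum_{\q_1\mid x_1}\cdots\sum_{\q_k\mid x_k}\mu_{(\q_1,\dots,\q_{k-1})}(s_{\q_k})\bmod3.
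\]
\end{mydef}
This symbol depends on the presentation, which we will choose at random.

\subsection{Reciprocity}
Let $X_1,\dots,X_k$ be disjoint sets of primes, each consisting only of split primes or only of inert primes. The \emph{colour} of $x\in\prod X_i$ is the list of the following residues modulo $3$, where $I$ runs over the words whose letters lie above distinct $x_i$:
\begin{itemize}
\item $\mu_I(s_\q)$, for $|I|\le k-2$ and $\q$ above an $x_i$ not used in $I$;
\item $\mu_I(w_a)$, for $|I|\le k-1$ and $a\le4$.
\end{itemize}
There are $O_k(1)$ colours. Each entry omits a coordinate, so the indicator of a colour is a cylinder function. For $\F_3$-valued $\Psi$, write $\partial\Psi=\sum_\omega(-1)^{|\omega|}\Psi(x^\omega)$. The next lemma is a form of Milnor's cyclic symmetry; compare \cite{Mor}.

\begin{lemma}\label{lem:cyclic}
Suppose the $2^k$ points $x^\omega$ have the same colour. Then, for any permutation $\pi$, the value $\partial[x_{\pi1},\dots,x_{\pi k}]$ is unchanged by rotating the entries cyclically.
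\end{lemma}
\begin{proof}
We may assume $x_i^0\ne x_i^1$ for all $i$, as otherwise these values vanish. Let $\mathcal A_k$ be the quotient of $\F_3\langle T_1,\dots,T_k\rangle$ by the monomials with a repeated letter. Define $\theta_k:\mathcal F\to\mathcal A_k^\times$ by
\begin{equation}\label{eq:theta}
\theta_k(\tau_\q)=1+(-1)^eT_i\quad\text{for }\q\mid x_i^e,
\end{equation}
sending the other generators to $1$.

By hypothesis, $\theta_k(w_a)-1$ is homogeneous of degree $k$. Similarly, for $\q\mid x_i^e$, we have $\theta_k(s_\q)\equiv1+P_\q$ modulo $T_i$, with $P_\q$ homogeneous of degree $k-1$ in the other letters. Thus $\theta_k(\varrho_\q)=1+(-1)^e[P_\q,T_i]$, and all other $\varrho_\p$ map to $1$. Lemma \ref{lem:rec} gives
\[
\sum_i[P_i,T_i]=0,\qquad\text{where }P_i=\sum_e(-1)^e\sum_{\q\mid x_i^e}P_\q.
\]
The coefficient of $T_{\pi1}\cdots T_{\pi k}$ in this identity is $\partial[x_{\pi1},\dots,x_{\pi k}]-\partial[x_{\pi2},\dots,x_{\pi k},x_{\pi1}]$.
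\end{proof}

\subsection{Multilinear character sums}
\begin{mydef}
A prime is \emph{tiny} if it is less than $z_1=\exp((\log H)^{1/1000})$. Cut $[z_1,\infty)$ into consecutive intervals $[P,P(1+\exp(-L^2)))$. A \emph{cell} is the set of primes in one such interval and one unit class modulo $9$. Its \emph{scale} is $\min(999,\lfloor1000L^{-1}\log\log P\rfloor)$. Cells of scale at most $997$, and their primes, are called \emph{medium}.
\end{mydef}
A cell contains a proportion $\gg1/\log P$ of the integers in its interval.

We use the following form of the prime number theorem \cite[Theorems 5.13 and 5.35]{IK}. Let $\chi$ be a finite order Hecke character of a field of bounded degree, with $\chi^2\ne1$. Let $Q$ be the absolute discriminant times the norm of the conductor. Then
\begin{equation}\label{eq:PNT}
\sum_{N\p\le x}\chi(\p)\ll x(\log xQ)^4\exp\Big(\frac{-c\log x}{\sqrt{\log x}+\log Q}\Big).
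\end{equation}
So the sum of $\chi$ over an interval as above, divided by the size of a cell, is very small if $\log Q\le(\log H)^{-1/2000}\log P$.

\begin{proposition}\label{prop:symb}
The presentation may be chosen so that the following holds for every odd $k$ with $5\le k<m$. Let $X_1,\dots,X_{k-1}$ be distinct medium cells, and let $X_k\subseteq[1,2H]$ be an inert cell of scale $999$. Let $y,y'\in\F_3^k$ satisfy
\begin{equation}\label{eq:nondeg}
(y_1-y_2)(y'_3-y'_4)-(y'_1-y'_2)(y_3-y_4)\ne0,
\end{equation}
and put
\[
\Psi(x)=\sum_{\pi\in S_k}y'_{\pi k}\,(y_{\pi(k-1)}-y_{\pi k})\,[x_{\pi1},\dots,x_{\pi k}].
\]
Then $\E\,\e(\Psi)f$ is very small for every cylinder function $f$ on $\prod X_i$.
\end{proposition}
\begin{proof}
Put $\kappa_\pi=\sum_{i\bmod k}y'_{\pi i}(y_{\pi(i-1)}-y_{\pi i})$ and $\Theta=\sum_{\pi k=k}\kappa_\pi[x_{\pi1},\dots,x_{\pi k}]$. By Lemma \ref{lem:cyclic}, $\partial\Psi=\partial\Theta$ on boxes of a single colour. For a colour class $A$, Lemma \ref{lem:box} then gives
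\[
|\E\one_A\e(\Psi)f|^{2^k}\le B(\one_A\e(\Psi))=B(\one_A\e(\Theta))\le B(\e(\Theta))^{2^{-k}}.
\]

We now randomize. Conjugate each $\tau_\p$, together with its Frobenius element, by an independent Haar random element of $G$. Then choose the lifts $s_\p$ independently and uniformly. There are $\exp(O(L^2))$ choices of the cells and of $y,y'$. So it suffices to show that the expected value of $B(\e(\Theta))$ is very small.

\emph{Step 1: a class function.} Boxes with some $x_i^0=x_i^1$ contribute a very small amount. Fix $x_i^0\ne x_i^1$ for $i<k$, and fix the $\tau_\q$ above these primes. Define $\theta=\theta_{k-1}$ by \eqref{eq:theta}. Let $\kappa$ be the linear form on $\mathcal A_{k-1}$ that sends $T_{\pi1}\cdots T_{\pi(k-1)}$ to $\kappa_\pi$ and kills lower degrees. For $q\in X_k$, the alternating sum of $\Theta(\cdot,q)$ over the first $k-1$ coordinates is $\kappa(\theta(s_q))$.

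The homomorphism $G\to\theta(\mathcal F)/\theta(\mathcal K)$ kills the inertia groups at all other primes $\p\nmid3$. It therefore does not depend on the remaining random choices, and neither does $\theta(\mathcal K)$. Take the Galois closure over $\Q$ of the field it defines, and adjoin the ninth roots of unity. Let $\Gamma$ be the resulting Galois group, which has bounded order. The subgroup $\Gamma_0$ fixing $K$ is a $3$-group of class at most $k-1$.

For $\gamma\in\Gamma$ with the same action on $\mu_9$ as the primes of $X_k$, let $\phi(\gamma)$ be the average of $\e(\kappa(u))$. Here $u\in\theta(\mathcal F)$ is a random lift of the image of $\gamma'^2$, and $\gamma'$ is a random conjugate of $\gamma$. Put $\phi(\gamma)=0$ for other $\gamma$. The variables $\e(\kappa(\theta(s_q)))$ are independent, with means $\phi(\mathrm{Frob}_q)$. We must therefore show that $\E_{q\in X_k}\phi(\mathrm{Frob}_q)$ is very small.

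\emph{Step 2: a commutator.} Put
\[
U=[\dots[[T_1,T_2],T_5],\dots,T_{k-1}],\qquad\Lambda=[[T_3,T_4],U].
\]
We claim that $\kappa(\Lambda)$ is the left side of \eqref{eq:nondeg}. Over $\F_3[\varepsilon]/\varepsilon^2$, the matrices
\[
N_i=\begin{pmatrix}1\\ \varepsilon y_i'\end{pmatrix}\begin{pmatrix}1-\varepsilon y_iy_i'&y_i\end{pmatrix}
\]
satisfy $\operatorname{tr}(N_{\pi1}\cdots N_{\pi k})=1+\varepsilon\kappa_\pi$. Hence
\[
\varepsilon\kappa(\Lambda)=\operatorname{tr}(\Lambda(N)N_k)=\operatorname{tr}\big([N_3,N_4]\,[U(N),N_k]\big).
\]
Say a matrix has shape $(a,a')$ if it equals $ae_{12}+\varepsilon a'e_{21}$ plus $\varepsilon$ times an upper triangular matrix. Then $[N_i,N_{i'}]$ has shape $(y_{i'}-y_i,\,y_i'-y_{i'}')$. Applying $[\,\cdot\,,N_i]$ turns shape $(a,a')$ into $(-a,a')$. A product of shapes $(a,a')$ and $(b,b')$ has trace $\varepsilon(ab'+a'b)$. Since $k$ is odd, the claim follows.

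\emph{Step 3: cancellation.} Let $z\in\Gamma_0$ be the group commutator modelled on $\Lambda$, formed from one $\tau_\q$ above each $x_i^0$. It is central in $\Gamma_0$ and maps to the class of $1+\Lambda$.

The coefficient of $T_i$ in $\theta$ is the Kummer character of the rational number $x_i^0/x_i^1$. Complex conjugation $\iota$ negates this character. As $k-1$ is even, $\iota z\iota$ also maps to the class of $1+\Lambda$. The element $z^*=z\iota z\iota$ is central in $\Gamma$, and its square maps to the class of $1+4\Lambda=1+\Lambda$. Therefore
\[
\phi(\gamma z^*)=\e(\kappa(\Lambda))\,\phi(\gamma).
\]
So $\phi$ is a bounded combination of irreducible characters on which $z^*$ acts by a primitive cube root of unity. The group $\Gamma$ is supersolvable, so each is induced from a Hecke character, whose order is then divisible by $3$. We have $\log Q\ll(\log H)^{0.998}$, and \eqref{eq:PNT} finishes the proof.
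\end{proof}

We fix such a presentation for the rest of the paper.

\section{Cubic twist families}\label{sec:twist}
\subsection{Grids}
\begin{mydef}
A \emph{grid} is a set $Y=\{bx_1\cdots x_r:x_i\in X_i\}$, where the $X_i$ are distinct cells and $b$ is a nonzero integer with only tiny prime factors. It is \emph{good} if
\begin{itemize}
\item it contains an integer of magnitude at most $H$;
\item $b$ has at most $2L/1000$ distinct prime factors;
\item for each scale and each unit class modulo $9$, the number of corresponding $X_i$ is within $L^{3/4}$ of $L/6000$.
\end{itemize}
A function on $Y$ has \emph{arity at most $k$} if it is a product of functions bounded by $1$, each depending on at most $k$ coordinates.
\end{mydef}
A good grid has $r\le L$ and lies in $[-2H,2H]$. Fix one for this section.

\subsection{A matrix bounding the corank}
Put $\OO=\Z_3[\zeta]$. The $3$-adic Tate module of $E_n$ is free of rank one over $\OO$. With the appropriate choice of $\OO$-structure, $G$ acts on it by the character $\rho_n=\rho_1\zeta^{\chi_n}$. Here $\rho_1$ is unramified outside $3$. Also $\rho_1\equiv1\bmod3$, since the flexes of $E_1$ are defined over $K$.

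For $n\in Y$, let $\Sigma$ be the set of $\p\nmid3$ with $3\nmid v_\p(n)$, and put $R=|\Sigma|\le3L$. Let $\mathcal I$ consist of $g_1$, $g_2$ and the $\tau_\p$ with $\p\in\Sigma$. We identify these index sets as $n$ varies in $Y$. For $i\in\mathcal I$, the number $u_i=(\rho_n(i)-1)/\lambda$ does not depend on $n$. We have $u_\p=1$ unless $\p$ is tiny.

For $y\in\OO^{\mathcal I}$, let $c_y$ be the $\rho_n$-cocycle on $\mathcal F$ with values $y_i$ on $\mathcal I$ and $0$ on the other generators. Thus $c_u=(\rho_n-1)/\lambda$. Applying \eqref{eq:magnus} to $\left(\begin{smallmatrix}\rho_n&c_y\\0&1\end{smallmatrix}\right)$ gives
\begin{equation}\label{eq:cocycle}
c_y(w)=\sum_{l\ge1}\lambda^{l-1}\sum_{I\in\mathcal I^l}\mu_I(w)\,u_{i_1}\cdots u_{i_{l-1}}y_{i_l}.
\end{equation}

Let $\mathcal V$ be the rational Tate module, and take dimensions over $\OO[1/3]$. The local Euler characteristic formula gives $\dim H^1(K_\lambda,\mathcal V)=2$, so the local cocycles at $\lambda$ form a space of dimension $3$. Their values on the four local generators therefore satisfy a linear relation with coefficients $a_1,\dots,a_4\in\OO$, not all divisible by $\lambda$. The class of $n$ in $\Q_3^\times/\Q_3^{\times3}$ is constant on $Y$, so we may use one relation for the whole grid.

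Fix a prime $\p_0$ above a coordinate of scale $999$. Let $M(n)$ be the $R\times(R+2)$ matrix whose rows are the linear forms
\begin{equation}\label{eq:rows}
u_\p c_y(s_\p)-y_\p c_u(s_\p)\quad(\p\in\Sigma\setminus\{\p_0\})\qquad\text{and}\qquad\sum_{i\le4}a_ic_y(w_i).
\end{equation}

\begin{lemma}\label{lem:matrix}
The left kernel of $M(n)$ has rank at least $s(n)-1$. Modulo $\lambda^l$, each entry of $M(n)$ is a sum of functions of at most $l+1$ coordinates.
\end{lemma}
\begin{proof}
The curve $E_n$ is isogenous to its quadratic twist by $-3$, so the Selmer group $H^1_f(K,\mathcal V)$ has dimension $s(n)$. Its cocycles form a space of dimension $s(n)+1$. They factor through $G$ and vanish on inertia outside $\Sigma\cup\{\lambda\}$, so they have the form $c_y$ after scaling. For $\p\in\Sigma$ we have $H^1(K_\p,\mathcal V)=0$, so they are locally multiples of $c_u$. They thus satisfy all the equations \eqref{eq:rows}, which gives the first claim. The second follows from \eqref{eq:cocycle}.
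\end{proof}

\subsection{Pairings on the kernels}
Let $\mathcal U\subset K^\times/K^{\times3}$ be generated by $\zeta$, $3$ and the $\varpi_\p$ with $\p\in\Sigma$. We identify $y\bmod\lambda$ with the $\alpha\in\mathcal U$ for which $c_y\equiv\chi_\alpha$. Then $y_\p\equiv v_\p(\alpha)$, and $u$ corresponds to $n$.

Write cubic Hilbert symbols additively. Modulo $\lambda$, the row at $\p$ is the tame symbol $(\alpha,n)_\p$. The last row is a nonzero linear form on $K_\lambda^\times/K_\lambda^{\times3}$, so it is $(\alpha,\gamma)_\lambda$ for some noncube $\gamma\in K_\lambda^\times$.

\begin{mydef}
Let $W$ be the group of $\alpha\in\mathcal U$ with $(\alpha,n)_\p=0$ for all medium $\p\in\Sigma$. Call $n$ \emph{generic} if
\begin{itemize}
\item every $\alpha\in W$ has equal valuations modulo $3$ at conjugate primes; and
\item every nontrivial $\alpha\in W$ has nonzero valuation modulo $3$ above at least three medium rational primes.
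\end{itemize}
This condition depends only on $M(n)\bmod\lambda$.
\end{mydef}

\begin{lemma}\label{lem:left}
Let $y'$ be a nonzero vector in the left kernel of $M(n)\bmod\lambda$, and put $y'_{\p_0}=0$. There is $\alpha'\in W\setminus\langle n\rangle$ with $v_\p(\alpha')\equiv y'_\p$ for all $\p\in\Sigma$ that are not tiny.
\end{lemma}
\begin{proof}
The group $\mathcal U$ embeds in $\prod_{v\in\Sigma\cup\{\lambda\}}K_v^\times/K_v^{\times3}$, since $K$ has class number one. It is isotropic by Hilbert reciprocity. The two dimensions are $R+2$ and $2R+4$, so it is its own annihilator.

Hence some $\alpha'\in\mathcal U$ has local components $n^{y'_\p}$ and $\gamma^{y'_\lambda}$. It clearly lies in $W$. If it were a power of $n$, its component at $\p_0$ would show it to be trivial, and then $y'=0$.
\end{proof}

For $l\ge1$, let $\mathcal Y_l$ be the set of reductions modulo $\lambda$ of the $y$ with $M(n)y\equiv0\bmod\lambda^l$. Define $\mathcal Y_l'$ in the same way on the left, and put $d_l=\dim\mathcal Y'_l$. Diagonalizing $M(n)$ over $\OO$ shows that
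\begin{equation}\label{eq:dims}
\dim\mathcal Y_l=d_l+2,\qquad d_1\ge d_2\ge\dots\ge s(n)-1.
\end{equation}
Using lifts that lie in the kernels modulo $\lambda^l$, the formula
\[
\langle y',y\rangle_l=\lambda^{-l}\,y'^{\,\top}M(n)\,y\bmod\lambda
\]
defines a bilinear pairing $\mathcal Y'_l\times\mathcal Y_l\to\F_3$. It is independent of the lifts and vanishes for $y'\in\mathcal Y'_{l+1}$.

\begin{mydef}
A function $f$ on $Y$ \emph{oscillates} if it has arity at most $m-1$, and $\E_Yf\cdot\psi(x_1\cdots x_r)$ is very small for every Dirichlet character $\psi$ of modulus at most $\exp(L^{30})$.
\end{mydef}

\begin{proposition}\label{prop:osc}
Let $l$ be odd with $3\le l\le2t+1$. Let $M_0$ be the reduction modulo $\lambda^l$ of $M(n)$ for some generic $n\in Y$, and take $y'\ne0$ in the corresponding $\mathcal Y_l'$. For all but at most nine $y\in\mathcal Y_l$, the function
\[
\one_{M(n)\equiv M_0}\cdot\e(\langle y',y\rangle_l)
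\]
is a combination of oscillating functions, with coefficients of total magnitude at most $1$.
\end{proposition}
\begin{proof}
Take $\alpha'$ from Lemma \ref{lem:left}, and discard those $y$ whose class $\alpha$ lies in $\langle n,\alpha'\rangle$. Then $n,\alpha,\alpha'$ are independent in $W$. By genericity, $y$ and $y'$ take single values $y_i,y'_i\in\F_3$ above each coordinate $x_i$. Moreover, every affine line in $\F_3^2$ misses the point $(y_i,y_i')$ for at least three medium $i$.

Choose two medium indices with different points, and then any third one. The line through the third point, parallel to the line through the first two, misses the point of some fourth index. These four indices satisfy \eqref{eq:nondeg}. Extend them to a list of $k=l+2$ coordinates as in Proposition \ref{prop:symb}.

Fix lifts of $y$ and $y'$ to the kernels of $M_0$. Extend $\lambda^la\mapsto\e(a)$ to a character $\eta$ of $\OO/\lambda^{l+1}$. Expanding the indicator in characters $\xi$ of the group of matrices modulo $\lambda^l$, we obtain the functions
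\[
\xi(M(n))\,\eta\big(y'^{\,\top}M(n)y\big).
\]
These have arity at most $k\le m-1$ by Lemma \ref{lem:matrix}.

In \eqref{eq:cocycle} and \eqref{eq:rows}, a term that survives modulo $\lambda^{l+1}$ and involves all $k$ chosen coordinates has a row above one of them and a word with one letter above each of the others. These terms contribute exactly $\lambda^l\Psi$ to $y'^{\,\top}M(n)y$. With the other coordinates fixed, our function is therefore $\e(\Psi)$ times a cylinder function. The same is true after multiplying by $\psi(x_1\cdots x_r)$, so Proposition \ref{prop:symb} applies.
\end{proof}

\section{Sieve weights on grids}\label{sec:sieve}
\subsection{The weights}
For squarefree $d$, define $\Omega_d$ by the Chinese remainder theorem. Let $2\le D\le H^{1/24}$. The upper bound sieve \cite[Lemma 6.3]{IK} provides weights $|\xi_d|\le1$, supported on squarefree $d\le D$, such that
\[
\nu(n)=\sum_d\xi_d\one_{n\in\Omega_d}
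\]
is nonnegative, equals $1$ on $\mathscr S$, and has mean $\bar\nu=\sum_d\xi_d|\Omega_d|/d\ll_gV(D)$. Note that $V(D)\gg_g(\log H)^{-g}$.

Let $q\le H^{3/4}$ be squarefree with no prime factor below $\exp(L^2)$. On the multiples of $q$, only those $d$ coprime to $q$ occur. So
\begin{equation}\label{eq:level}
\sum_{|n|\le2H,\ q\mid n}\nu(n)=\frac{4H}q\big(\bar\nu+O(\exp(-L^2/2))\big).
\end{equation}
Let $\mathcal Q$ be a set of primes in $(\exp(L^2),H^{1/4}]$ with reciprocal sum $\sigma$, and let $\omega_{\mathcal Q}(n)$ count those dividing $n$. Expanding the square and using \eqref{eq:level} gives
\begin{equation}\label{eq:turan}
\sum_{|n|\le2H}\nu(n)\,(\omega_{\mathcal Q}(n)-\sigma)^2\ll_g(\sigma+1)HV(D).
\end{equation}

\begin{lemma}\label{lem:good}
The integers $0<|n|\le H$ outside good grids have total $\nu$-weight $o(HV(D))$.
\end{lemma}
\begin{proof}
Consider the integers with two prime factors, possibly equal, in one cell, or with more than $L/2000$ distinct prime factors below $\exp(L^2)$. There are $O_A(H(\log H)^{-A})$ of these for every $A$. Since $\sum_{|n|\le H}\nu(n)^2\ll H(\log H)^{O(1)}$, Cauchy--Schwarz disposes of them. The other conditions follow from \eqref{eq:turan}, as $n$ has at most three prime factors above $H^{1/4}$.
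\end{proof}

\subsection{Oscillation against the weights}
In the rest of this section, $D=H^{\beta/4m}$. We take $Y$ to be a good grid with $m$ cells that meet $(H^\beta,H^{\beta'}]$, and call these $m$ coordinates \emph{long}.

\begin{proposition}\label{prop:weights}
If $f$ oscillates on $Y$, then $\E_Yf\nu\ll\exp(-L^{10})$.
\end{proposition}
\begin{proof}
We begin with a trivial bound. Let $d\le D$ and $a\in\Omega_d$. Let the long coordinates range over all integers coprime to $d$ in their intervals, and the other coordinates over their cells. Then
\begin{equation}\label{eq:trivial}
\#\{x:\ n\equiv a\bmod d\}\le\exp(L^3)\,|Y|/d.
\end{equation}
Indeed, a prime dividing both $n$ and $d$ is at most $\log H$, so it divides $b$. Hence $(n,d)\le\exp(L^2)$, and we count in one long coordinate.

Put $z=\exp(L^{12})$. Write $d=d_0r$, where $d_0$ is the product of the prime factors of $d$ up to $z$. By \eqref{eq:trivial} and Rankin's trick with exponent $1/\log z$, the terms with $d_0>\exp(L^{30})$ contribute $O(\exp(-L^{17}))$. Fix a smaller $d_0$ and $a_0\in\Omega_{d_0}$. We claim that
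\begin{equation}\label{eq:claim}
\sum_rg^{\omega(r)}\max_{(a,r)=1}\Big|\E_Yf\one_{n\equiv a_0\,(d_0)}\Big(\one_{n\equiv a\,(r)}-\frac1r\Big)\Big|\ll\frac{z^{-c}}{d_0},
\end{equation}
where $r\le D$ runs over squarefree integers with no prime factor up to $z$. The term $r=1$ vanishes.

Fix the coordinates that are not long, and write $n=b'x_1\cdots x_m$. Extend $f$ by zero to the $m$ intervals, where it is a cylinder function. Split the intervals into progressions modulo $d_0$; each has at least $D^{3m}$ terms. On a product $I$ of such progressions, put
\[
\mathcal E(r)=\max_{(a,r)=1}\big|\E_If\,(r\one_{n\equiv a\,(r)}-1)\big|\le3.
\]

Give each $r>1$ probability proportional to $g^{\omega(r)}/r$. The normalizing sum lies between $1$ and $(\log H)^g$, and a prime $\ell$ divides $r$ with probability at most $2g/\ell$. Draw $N=\lfloor z^{1/3}\rfloor$ independent samples. With probability $1-O(z^{-1/3})$, they are coprime to each other and to $b'$. In that event Theorem \ref{thm:BV} applies, so the expected value of $\mathcal E(r)$ is $O(z^{-c})$.

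Sum this over the products of reduced progressions on which $n\equiv a_0$, and over the fixed coordinates, using \eqref{eq:trivial}. This gives \eqref{eq:claim} with a smaller $c$.

Summing \eqref{eq:claim} over $d_0$ and $a_0$ costs a factor $(\log H)^{O(1)}$. What remains is at most $\exp(L^{31})$ times the largest of the $|\E_Yf\one_{n\equiv a_0\,(d_0)}|$. Expanding the congruence in Dirichlet characters shows that this is very small.
\end{proof}

\subsection{Most twists are generic}
Without weights, the next result is close to the vanishing of the smaller isogeny Selmer group in \cite[Section 1]{KS}.

\begin{proposition}\label{prop:generic}
We have $\E_Y\nu\one_{n\text{ not generic}}\ll(\log H)^{-1/10}\,\E_Y\nu+\exp(-L^9)$.
\end{proposition}
\begin{proof}
The group $W$ is stable under conjugation, so it is the sum of two eigenspaces. Let $\varpi_i$ be the chosen generator of the first prime above $x_i$. If $n$ is not generic, then $W$ contains a nontrivial class of one of the forms
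\begin{itemize}
\item[$(+)$] $\alpha=\alpha_0\prod x_i^{e_i}$, where $\alpha_0$ is a product of primes dividing $3b$, and $e_i\ne0$ for at most two medium $i$;
\item[$(-)$] $\alpha=\alpha_0\prod(\varpi_i/\bar\varpi_i)^{e_i}$, where $e_i=0$ for inert $i$, and $\alpha_0$ lies in the group generated by $\zeta$ and the $\varpi_\p/\bar\varpi_\p$ with $\p\mid b$.
\end{itemize}
We may exclude $\alpha=\zeta^{\pm1}$, since some medium $x_i$ is not $\pm1$ modulo $9$.

Fix the sign, $\alpha_0$ and the $e_i\in\F_3$. If some $e_{i_0}$ is nonzero, let $\sigma_0$ be the scale of $X_{i_0}$; otherwise let $\sigma_0=0$. Let $J$ be the set of medium $i$ with $e_i=0$ whose scale differs from $\sigma_0$ by at least $2$. In case $(+)$, keep only the split $i$. If $\alpha\in W$, then $\alpha$ is a cube modulo $\varpi_i$ for $i\in J$. So
\begin{equation}\label{eq:indicator}
\one_{\alpha\in W}\le3^{-|J|}\prod_{i\in J}(1+f_i),\qquad f_i=\Big(\frac\alpha{\varpi_i}\Big)_3+\Big(\frac\alpha{\varpi_i}\Big)_3^{-1}.
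\end{equation}
We show that each nonconstant term is a sum of $\exp(O(L))$ oscillating functions.

Suppose $i_0$ exists, and expand further into products of symbols. These have arity at most $2$. Take $i\in J$ occurring in a product, and fix all coordinates except $x_i$ and $x_{i_0}$. By cubic reciprocity, the product times $\psi$ equals
\[
\Big(\frac{x_{i_0}}{\varpi_i}\Big)_3^{\pm1}\quad\text{or}\quad\Big(\frac{x_i}{\varpi_{i_0}}\Big)_3^{\pm1}
\]
times bounded functions of one variable. Apply Cauchy--Schwarz with the larger variable outside. Extend its range to all primes of $K$ or of $\Q$, as appropriate, with norm in its interval. The off-diagonal terms are sums of nontrivial cubic characters. They are very small by \eqref{eq:PNT}, as the scales differ by at least $2$.

Suppose instead that $\alpha=\alpha_0$. The average of a product of the $f_i$ times $\psi$ then factors over the coordinates. We detect the cells by characters $\psi'$ modulo $9$.
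\begin{itemize}
\item In case $(+)$, we have $f_i=\sum_{\q\mid x_i}(\alpha/\q)_3$. The character $(\alpha/\cdot)_3\cdot(\psi\psi')\circ N$ has nontrivial square, because conjugation inverts its first factor and fixes its second. So \eqref{eq:PNT} applies to $x_i$.
\item In case $(-)$, the symbol $(\alpha/\varpi_i)_3$ is a constant times a cubic Dirichlet character of $x_i$ that is ramified at a prime other than $3$. If $\psi^2$ is unramified outside $3$, then \eqref{eq:PNT} applies to $x_i$. Otherwise it applies to any coordinate of scale $999$.
\end{itemize}

There are $\exp(O(L))$ choices of $\alpha_0$ and the $e_i$. By Proposition \ref{prop:weights}, it remains to sum $3^{-|J|}$ over them. For a given $\sigma_0$, the exponents at $\zeta$, at $3$, at the primes that are not medium and at the excluded scales can be chosen in at most $3^{0.008L}$ ways. Among the other coordinates, the split ones and the inert ones each number between $0.496L$ and $0.5L$. The sum is therefore
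\[
\ll3^{0.008L}\big(L^23^{-0.496L}+(2+\tfrac13)^{0.5L}\,3^{-0.496L}\big)\ll(\log H)^{-1/10}.\qedhere
\]
\end{proof}

\section{The distribution of Selmer coranks}\label{sec:final}
\subsection{Sifted sets}
\begin{proof}[Proof of Theorem \ref{thm:sieve}]
Take $D$ and $Y$ as in Proposition \ref{prop:weights}. For $n\in Y$, put $Z_l=3^{d_l}-1$ if $n$ is generic and $d_l\ge j$, and put $Z_l=0$ otherwise.

Let $l$ be odd with $3\le l\le2t+1$. For $y'\in\mathcal Y'_l$, we have
\[
\one_{y'\in\mathcal Y'_{l+2}}\le3^{-d_l-2}\sum_{y\in\mathcal Y_l}\e(\langle y',y\rangle_l).
\]
Sum this against $\nu$, over the nonzero $y'$ and over the generic values of $M(n)\bmod\lambda^l$ with $d_l\ge j$. There are $\exp(O(L^2))$ terms. Propositions \ref{prop:osc} and \ref{prop:weights} handle all but nine values of $y$ in each, so
\[
\E_Y\nu Z_{l+2}\le\E_Y\nu\,3^{-d_l}Z_l+O(\exp(-L^9)).
\]
We use $3^{-d_l}Z_l\le1$ for $l=3$, and $3^{-d_l}Z_l\le3^{-j}Z_l$ at the other $t-1$ steps. This gives
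\[
\E_Y\nu Z_{2t+3}\le3^{-j(t-1)}\,\E_Y\nu+O(\exp(-L^9)).
\]
If $n$ is generic and $s(n)>j$, then $Z_{2t+3}\ge3^j-1$ by \eqref{eq:dims}. With Proposition \ref{prop:generic}, we obtain
\[
\E_Y\nu\one_{s(n)>j}\le2\cdot3^{-jt}\,\E_Y\nu+O(\exp(-L^9)).
\]

The grids are disjoint and lie in $[-2H,2H]$, so their total weight is $\ll_gHV(D)\ll_gHV(H^{\beta/m})$. Together with Lemma \ref{lem:good}, this gives the first assertion. Every element of these grids is divisible by $m$ distinct primes in $(H^\beta/2,2H^{\beta'}]$. If $m\beta'\le1/2$, summing \eqref{eq:level} over the products of such primes gives the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
Choose $\epsilon>0$ with $2(1+\epsilon)\kappa<j\log3$. For large $t$, take $\beta=\frac14\exp(-(1+\epsilon)m)$ and $\beta'=1/4$. By \eqref{eq:turan} with $D=H^{1/24}$, the number of $n\in\mathscr S$ with fewer than $m$ prime factors in $(H^\beta,H^{\beta'}]$ is $\ll_{g,\epsilon}m^{-1}HV(H^{1/2})$. By Theorem \ref{thm:sieve}, the number of other $n\in\mathscr S$ with $s(n)>j$ is at most
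\[
C_gC\,3^{-jt}(m/\beta)^\kappa HV(H^{1/2}).
\]
Let $H$ and then $t$ tend to infinity.
\end{proof}

\subsection{Shifted primes}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We sieve at height $2H$. For a prime $\ell$, take $\Omega_\ell=\{h\}$, unless $\ell\mid h$ and $\ell>\log2H$, in which case take $\Omega_\ell$ empty. The sifted set contains every nonzero $p+h$ with $\sqrt{2H}<p\le H$. We have $V(z)\ll1/\log z$ uniformly in $h$, and the hypothesis of Corollary \ref{cor:dim} holds with $\kappa=1$. As $1<\log3$, we may take $j=2$. With \eqref{eq:parity}, this proves (1).

By \cite{BS},
\[
w(n)=-w_3(n)\prod_{\ell\equiv2\,(3),\ 3\nmid v_\ell(n)}(-1),
\]
where $w_3(n)=-1$ if the cubefree part of $n$ is $\pm1$ or $\pm3$ modulo $9$, and $w_3(n)=1$ otherwise. Put $n'=3^{-v_3(n)}n$. Then
\[
w(n)=\operatorname{sgn}(n)\,\epsilon_3(n)\prod_{\ell\equiv2\,(3)}\epsilon_\ell(n),\qquad\epsilon_3(n)=-w_3(n)\Big(\frac{n'}3\Big),
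\]
where the sign $\epsilon_\ell(n)$ depends only on $v_\ell(n)$ and equals $1$ unless $\ell^2\mid n$. The means of $\epsilon_3$ on $3\Z_3$, $1+3\Z_3$ and $2+3\Z_3$ are $0$, $-1/3$ and $1/3$. Its mean on $h+\Z_3^\times$ therefore has magnitude at most $1/6$.

By the Brun--Titchmarsh inequality for $\ell\le H^{1/4}$ and the trivial bound beyond, $O(\pi(H)/A)$ primes $p$ have $\ell^2\mid p+h$ for some $\ell>A$, for any fixed $A$. So, outside an arbitrarily small proportion of the primes, $w(p+h)$ is determined by the sign of $p+h$ and its class to a fixed modulus. The prime number theorem in progressions shows that each root number occurs for a proportion at least $5/12-o(1)$. This proves (2).

For (3), take $j=1$, $\beta=1/8m$ and $\beta'=2\beta$, and put $P_m=(\log2)^m/m!$. Let $\omega$ be the number of distinct prime factors of $p+h$ in $((2H)^\beta,(2H)^{\beta'}]$. Bonferroni's inequality gives
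\[
\one_{\omega\ge m}\ge\binom\omega m-m\binom\omega{m+1}.
\]
A product of $m+1$ of these primes is at most $H^{1/3}$, and only $O(m)$ of them divide $h$. We apply the Bombieri--Vinogradov theorem together with the above approximation to the root number, chosen after $m$. It shows that at least
\[
\big(\tfrac5{12}(1-\log2)P_m-o(1)\big)\,\pi(H)
\]
primes have $w(p+h)=+1$ and $\omega\ge m$.

By Theorem \ref{thm:sieve}, at most $Cm^23^{-t}P_m\,\pi(H)$ of them have $s(p+h)>1$, where $C$ is absolute. Fix $t$ so that $C(2t+4)^23^{-t}<1/10$. Since $\frac5{12}(1-\log2)>1/8$, a positive proportion of the primes remains. They satisfy $s(p+h)=0$ by \eqref{eq:parity}.
\end{proof}

\end{document}
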